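\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{oq}{Open Question}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\hub}{\mathtt{hub}}
\newcommand{\prt}{\mathtt{par}}
\newcommand{\lead}{\mathtt{lead}}
\newcommand{\adh}{\mathtt{adh}}
\newcommand{\cp}{\mathtt{copy}}
\newcommand{\tw}{\mathrm{tw}}

\begin{document}

\title{Constant-Size Distributed Interactive Proofs\\ for All Minor-Closed Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a \emph{distributed interactive proof} (DIP), the vertices of a network exchange short messages with an untrusted prover in order to decide whether the network has a given property. Gil and Parter (DISC 2025) verified planarity in five rounds with messages of $O(\log\log n+\log\Delta)$ bits, where $n$ is the number of vertices and $\Delta$ is the maximum degree. They later reduced the total communication per vertex to $O(\log^*n+\log\Delta)$ bits, using $O(\log^*n)$ rounds.

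We show that neither $n$ nor $\Delta$ has to appear in these bounds, and that this holds far beyond planarity.
\begin{itemize}
\item \emph{Every} minor-closed family has a $3$-round DIP with $O(1)$ proof size.
\item The same holds for every $\mathrm{CMSO}_2$ property of graphs of bounded treewidth, and for the non-existence of $k$ disjoint paths between given terminals in graphs that exclude a fixed minor. The structural assumption is verified as part of the protocol.
\end{itemize}
The protocols are public-coin, have perfect completeness, and work in anonymous networks. The main step reduces the absence of a minor to statements about graphs of bounded treewidth that the network can simulate, all at once, with constant congestion.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A vertex that sees only its neighbors cannot tell whether its network is planar, or whether it excludes some other fixed minor. A prover can help. In a \emph{proof labeling scheme} \cite{KKP10} the prover hands every vertex a label, and each vertex compares its label with those of its neighbors. In a \emph{distributed interactive proof} \cite{KOS18} the vertices may also challenge the prover with random bits before they decide.

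Planarity has been the main test case for the value of such interaction. Naor, Parter and Yogev \cite{NPY20} gave a three-round protocol with $O(\log n)$ bits. Feuilloley et al.\ \cite{FFM21} reached this size without interaction, proved that it is then optimal, and asked whether compact proofs exist for all minor-closed families. Gil and Parter \cite{GP25a} went below the logarithm. They obtained five rounds and $O(\log\log n+\log\Delta)$ bits for planarity, and $O(\log\log n)$ bits for outerplanar graphs, series-parallel graphs and graphs of treewidth at most $2$. In a sequel \cite{GP25b} they achieved the same sizes in three rounds, and gave $O(r)$-round protocols for planarity with $O(\log^{(r)}n+(\log\Delta)/r)$ bits for every $r\le\log^*n$. The sequel asks whether the dependence on $\Delta$ can be removed, and whether $O(\log^*n)$ bits suffice in a constant number of rounds. All the families treated in these two papers are planar. We know of no published sublogarithmic bound for toroidal graphs or for graphs of treewidth $3$. This suggests a more general question.

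\begin{question}\label{q:main}
How many bits must a vertex exchange with the prover in order to verify that the network belongs to a given minor-closed family?
\end{question}

We prove that a constant number of bits, sent in three rounds, always suffices.

\paragraph{Model.}
We use the model of \cite{KOS18} in the form adopted in \cite{GP25a}. The network is a connected graph $G$. In a three-round protocol the prover sends a label to every vertex, every vertex replies with a random string, and the prover sends a second label. A vertex then accepts or rejects as a function of its input (if there is one), its random string, its labels, and the labels of its neighbors. The instance is accepted if all vertices accept. A protocol has \emph{perfect completeness} if on every yes-instance some prover is always accepted. It has \emph{soundness error} $\epsilon$ if on every no-instance every prover is accepted with probability at most $\epsilon$. The \emph{proof size} is the length of the longest label. Our verifiers use no identifiers, no port numbers, no shared randomness and no knowledge of $n$. Their random strings obey the same length bound as the labels.

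\paragraph{The challenge of constant size.}
Labels of constant size cannot name a vertex, a position on a path or a bag of a tree decomposition. They cannot describe the cyclic order around a vertex of large degree either. A separate difficulty is that the structure theorem for graphs with no $H$-minor \cite{RS16} is only approximate: a graph with the promised structure may still contain $H$. A protocol for an exact family must rule out a minor whose branch vertices may be anywhere, and whose paths may run through the whole network.

\paragraph{Our results.}
In the following statements $\ell\ge1$ is arbitrary, and the hidden constants depend only on the family being verified.

\begin{theorem}\label{thm:main}
Every minor-closed family of graphs has a $3$-round distributed interactive proof with perfect completeness, soundness error $2^{-\ell}$ and proof size $O(\ell)$.
\end{theorem}

For constant $\ell$ this answers Question~\ref{q:main}. The case of planar graphs settles Open Question~1 of \cite{GP25a} and the two questions of \cite{GP25b} quoted above. The theorem also covers, for example, embeddability in any fixed surface, linkless and knotless embeddability, treewidth at most $k$, and $K_h$-minor-freeness. Interaction cannot be dispensed with, since one-round protocols for planarity need $\Omega(\log n)$ bits even with shared randomness \cite{GP25a}.

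On the way we prove a version of Courcelle's theorem. The logic $\mathrm{CMSO}_2$ quantifies over vertices, edges and sets of them, and can count modulo constants. It expresses Hamiltonicity and non-$3$-colorability, among many other properties.

\begin{theorem}\label{thm:mso}
For every $k$ and every $\mathrm{CMSO}_2$ sentence $\varphi$, the family of graphs that have treewidth at most $k$ and satisfy $\varphi$ has a protocol with the parameters of Theorem~\ref{thm:main}.
\end{theorem}

Our method also applies to networks with inputs. Suppose that every vertex holds a set of colors from a fixed finite palette. A \emph{pattern} $\Pi$ is a finite graph colored in the same way. A \emph{model} of $\Pi$ in $G$ is a subdivision of $\Pi$ contained in $G$, in which every branch vertex has all the colors of the vertex of $\Pi$ that it represents. The graph $G$ is \emph{$\Pi$-free} if it has no such model.

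\begin{theorem}\label{thm:pattern}
For every $h$ and every pattern $\Pi$, the family of colored graphs that are $K_h$-minor-free and $\Pi$-free has a protocol with the parameters of Theorem~\ref{thm:main}.
\end{theorem}

If $\Pi$ is a matching whose $2k$ vertices have distinct colors, this verifies that $k$ given pairs of terminals \emph{cannot} be joined by disjoint paths.

\paragraph{Open problems.}
One round is too few and three rounds suffice, so one case remains.

\begin{oq}
Does planarity have a $2$-round protocol with constant proof size?
\end{oq}

Our proof uses surfaces, and it does not extend to all graphs of bounded degree.

\begin{oq}
Does Theorem~\ref{thm:main} hold for the family of graphs that contain no subdivision of a fixed graph $H$?
\end{oq}

We have not tried to control the constants, which are very large.

\subsection{Additional Related Work}

\paragraph{Certification beyond planarity.}
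Proof labeling schemes of size $O(\log n)$ were given for bounded genus \cite{FFM23,EL22} and for several small excluded minors \cite{BFP24}. For $\mathrm{MSO}_2$ properties of graphs of bounded treewidth, the bound $O(\log^2n)$ of \cite{FMRT24} was improved to $O(\log n)$, first for bounded pathwidth \cite{BC25} and then in general by Cook, Kim and Masa\v{r}\'{\i}k \cite{CKM25}. Like them, we build on the decompositions of Boja\'nczyk and Pilipczuk \cite{BP16}. Montealegre, R\'{\i}os-Wilson, Suomela and Theyssier \cite{MRST26} showed that constant-size labels capture all $\mathrm{MSO}_1$ properties in a game between a prover and a \emph{disprover}. A disprover can point to a forbidden minor, whereas a random challenge cannot, so their theorem does not yield a DIP.

\paragraph{Sources of the techniques.}
Our randomized test is a variant of the spanning tree test of \cite{NPY20}; see also the leader test of \cite{MRST26}. The layers that we use are adapted from Baker \cite{Baker94}. Bounding the crossings of a minimal linkage by the vital linkage theorem \cite{RS21} is a known method, and Lemma~\ref{lem:exchange} was inspired by the combing lemma of Golovach, Stamoulis and Thilikos \cite{GST23}. Their lemma concerns an embedded annulus with rails, while ours needs neither an embedding nor rails. Replacing one side of a small separator by a small graph with the same folio is also standard \cite{RS13,BFL16}. The routing argument in Lemma~\ref{lem:coarsen} is that of \cite[Section~5]{BP16}, applied to bags of unbounded size. Geniet and Giocanti \cite{GG26} have extended the methods of \cite{BP16} to such bags in their work on the basis number.

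\section{Preliminaries and Definitions}\label{sec:prelim}

\paragraph{Conventions.}
Graphs are finite, and simple unless stated otherwise. Graphs have \emph{vertices}, and the trees that index their decompositions have \emph{nodes}. A node counts as its own ancestor and descendant. A quantity is \emph{bounded} if it is at most a function of the fixed parameters.

The \emph{size} of a pattern, and of any of its models, is the number of vertices plus the number of edges of the pattern. To \emph{promote} a vertex of a model is to declare it a branch vertex. This subdivides an edge of the pattern and increases the size by at most $2$. For every graph $H$ there is a finite set of uncolored patterns such that a graph has an $H$-minor if and only if it has a model of one of them.

\paragraph{Decompositions.}
A \emph{decomposition} of $G$ is a tree $T$ with root $o$ and a partition of $V(G)$ into \emph{margins} $V_t$, $t\in T$. Only $V_o$ may be empty, and every edge must join the margin of some node to the margin of one of its ancestors. Let $C_t$ be the union of the margins of the descendants of $t$. The \emph{adhesion} $A_t$ is the set of vertices outside $C_t$ with a neighbor in $C_t$. The decomposition is \emph{connected} if $G[C_t]$ is connected for all $t\ne o$. Its \emph{completion} $G^T$ is obtained by turning every adhesion into a clique.

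\begin{observation}\label{obs:connected}
Let $t\neq o$ be a node of a connected decomposition. The adhesion of every child of $t$ meets $V_t$. In $G^T$, the set $V_t$ is connected and every vertex of $A_t$ has a neighbor in it.
\end{observation}
\begin{proof}
The first statement holds because $G[C_t]$ is connected. For the others, take paths through $C_t$ and replace each passage through the set $C_{t'}$ of a child $t'$ by an edge inside $A_{t'}$.
\end{proof}

\paragraph{Congested extensions.}
A supergraph $G'$ of $G$ is a \emph{$c$-congested extension} of $G$ if every $x\in V(G')$ can be given a nonempty connected set $B_x\subseteq V(G)$, its \emph{host}, such that:
\begin{itemize}[nosep]
\item $v\in B_v$ for all $v\in V(G)$;
\item hosts of adjacent vertices intersect or are joined by an edge of $G$;
\item every vertex of $G$ lies in at most $c$ hosts.
\end{itemize}
Such extensions compose, and the congestions multiply. Also $\tw(G')+1\le c\,(\tw(G)+1)$, since we may replace each bag by the set of vertices whose hosts meet it.

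\begin{lemma}[\cite{BP16}]\label{lem:bp}
For every $k$ there is $c$ such that every graph of treewidth at most $k$ has a $c$-congested extension on the same vertex set that is chordal and has clique number at most $c$.
\end{lemma}
\begin{proof}
We translate two results of \cite{BP16}. Call a family of vertex sets \emph{$c$-captured} if there is a collection of rooted subtrees of $G$, at most $c$ through any vertex, with the following property: for each set $X$ of the family, some vertex lies in a subtree with root $v$ for every $v\in X$. The sets then have size at most $c$. Turning them all into cliques gives a $(c+1)$-congested extension, in which $v$ is hosted on itself and the subtrees rooted at $v$.

It is proved in \cite[Sections~4 and~5]{BP16} that, for some function $f$, (i) every graph of pathwidth at most $k$ has a tree decomposition whose bags are $f(k)$-captured, and (ii) every graph of treewidth at most $k$ has a connected decomposition with $V_o=\emptyset$ whose adhesions are $f(k)$-captured and in which every $G^T[V_t]$ has pathwidth at most $2k+1$.

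Take the completion in (ii). Apply (i) to each of the disjoint graphs $G^T[V_t]$ and turn the bags into cliques. Finally, join $V_t$ completely to $A_t$ for all $t$. By Observation~\ref{obs:connected}, in this last step we may host $v$ on itself and the margins $V_t$ with $v\in A_t$. All three steps have bounded congestion. The result is glued along cliques from chordal graphs of bounded clique number.
\end{proof}

\paragraph{Results from graph minor theory.}
A graph $\Gamma$ is \emph{$a$-almost-embedded} if it is the union of a graph $\Gamma_0$, drawn in a closed connected surface of Euler genus at most $a$, and at most $a$ pairwise disjoint graphs called \emph{vortices}, as follows. Each vortex has a closed disk, and these disks are disjoint. The disk meets the drawing exactly in the vertices $v_1,v_2,\dots$ that the vortex shares with $\Gamma_0$, and they appear on its boundary in this order. The vortex has a path decomposition of width at most $a$ whose $j$-th bag contains $v_j$. The \emph{torso} of a bag of a tree decomposition is the subgraph that it induces, with its intersection with each adjacent bag turned into a clique.

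\begin{theorem}[\cite{RS16}]\label{thm:structure}
For every $h$ there is $a$ such that every $K_h$-minor-free graph has a tree decomposition in which adjacent bags share at most $a$ vertices and every torso becomes $a$-almost-embedded after at most $a$ vertices are deleted.
\end{theorem}

A \emph{linkage} is a subgraph whose components are paths. It is \emph{vital} if it contains all vertices and no other linkage joins the same pairs of ends.

\begin{theorem}[\cite{RS21}]\label{thm:vital}
For every $b$, the graphs that have a vital linkage with at most $b$ paths have bounded treewidth.
\end{theorem}

The next result holds for graphs that exclude an apex graph as a minor. We state the case that we need.

\begin{theorem}[\cite{FGT11}]\label{thm:contraction}
For all $a$ and $k$, every connected graph of Euler genus at most $a$ and sufficiently large treewidth can be contracted to a graph obtained from the $k\times k$ grid by triangulating the inner faces and joining one corner to all boundary vertices.
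\end{theorem}

\section{Technical Overview}

\paragraph{One randomized test.}
We use randomness only to check that every component of some auxiliary graph contains exactly one marked vertex. With this test the prover can add virtual vertices and edges to the network, provided that they form an extension of bounded congestion. It can also prove that two short chains of pointers end at the same vertex, which removes the need for identifiers. Together with Lemma~\ref{lem:bp}, this verifies any $\mathrm{CMSO}_2$ sentence on a virtual graph of bounded treewidth (Section~\ref{sec:schemes}). Everything after that point is deterministic.

\paragraph{From bounded treewidth to layered graphs.}
Consider a plane graph, and peel off its outer face repeatedly. The resulting connected layers form a tree, and a bounded number of consecutive layers has bounded treewidth. So the verifier can evaluate any sentence that concerns a bounded range of depths. A model of $\Pi$, however, may span all depths.

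We show that any model can be pulled up to the first few layers. The paths of a suitably minimal model do not go much deeper than its deepest branch vertex (Lemma~\ref{lem:depth}). To move the branch vertices, the prover attaches a bounded list of \emph{gadgets} to selected layers. It claims that whatever a model does below such a layer can also be done in one of the gadgets. When this claim is applied just above the deepest branch vertex, it concerns a bounded range of depths, and so it can be checked.

It is not obvious that bounded lists exist, because a model can enter a layer at arbitrarily many positions. The reason is an exchange property (Lemma~\ref{lem:exchange}). If two systems of $q$ disjoint paths cross many connected layers, Menger's theorem lets us switch from one system to the other. The switch permutes the paths in a way that we cannot control. But some pair of permutations, one for each direction, is available in many places, and switching back and forth $q!$ times gives the identity. The verifier never learns an embedding, which is why the degree does not matter. Section~\ref{sec:surface} constructs such layers for almost-embedded graphs.

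\paragraph{From layered graphs to minor-closed families.}
It remains to combine the torsos of Theorem~\ref{thm:structure}. Each torso is verified separately, with every subtree below it replaced by a small equivalent graph. For this the vertices of each adhesion must be connected to each other with bounded total congestion, which may be impossible in the given decomposition. In Section~\ref{sec:gluing} we merge nodes until it becomes possible. A merged node consists of a part of bounded treewidth with almost-embedded pieces attached to it, and a second application of the same replacement argument handles it.

\section{Schemes and Graphs of Bounded Treewidth}\label{sec:schemes}

This section reduces protocol design to the design of deterministic certificates, and proves Theorem~\ref{thm:mso}. A \emph{labeled graph} is a graph whose vertices and half-edges carry labels from a fixed finite alphabet. We allow loops and parallel edges in labeled graphs, because a dishonest prover may create them. They have no effect on $\Pi$-freeness, and the honest prover builds only simple graphs.

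Let $G^{(c)}$ have $c$ copies $(v,1),\dots,(v,c)$ of each vertex $v$. Copies of the same vertex are adjacent. For every edge $uv$, each copy of $u$ is joined to each copy of $v$ by an edge \emph{over} $uv$. For constant $c$, a labeled subgraph of $G^{(c)}$ can be described by labels of constant size on $G$.

A \emph{scheme} lets the prover append a constant number of bits, the \emph{certificate}, to all labels. It then imposes finitely many constraints of three kinds.
\begin{itemize}
\item A \emph{local constraint} restricts the label of each vertex, or the four labels on the ends and halves of each edge.
\item A \emph{sum constraint} refers to a finite commutative monoid. Every label specifies an element, and the element of each vertex must be the sum of the elements of its half-edges.
\item A \emph{leader constraint} refers to a subgraph of $G^{(c)}$ with marked vertices, described by the labels. Every component of this subgraph must contain exactly one marked vertex.
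\end{itemize}
The scheme \emph{accepts} $G$ if some certificate satisfies all constraints. A scheme accepts a graph if and only if it accepts every component. Finitely many schemes can be imposed together, each on a subgraph specified by the labels. With the monoid $\{0,1,{\ge}2\}$, a sum constraint can require that a vertex has exactly one, or at most one, half-edge of a given kind.

\begin{lemma}\label{lem:compile}
Let $\mathcal F$ be a family of colored graphs that exclude a fixed minor. Suppose that some scheme accepts a connected simple graph if and only if it is in $\mathcal F$. Then $\mathcal F$ has a protocol with the parameters of Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
We first provide edge labels, as is done for planar graphs in \cite{GP25a}. Graphs that exclude a fixed minor have a proper coloring $\chi$ with boundedly many colors in which any two color classes induce a forest of stars \cite{NO03}. The prover gives $v$ the value $\chi(v)$ and a string $\phi_v(i)$ for each color $i$, and the vertices check that $\chi$ is proper. The label of an edge $uv$ is defined as $\phi_u(\chi(v))\oplus\phi_v(\chi(u))$. Its first half belongs to the end of smaller color. In any graph, both ends compute the same label. In a yes-instance the prover can realize any edge labeling, by writing each label at the leaf of its star and zeros at the center.

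In the first round the prover sends the certificate, together with a copy of the inputs that each vertex checks. Local and sum constraints are checked directly. Consider a leader constraint with subgraph $J$. In the second round a random bit $r(x)$ is drawn for every vertex $x$ of $J$. In the third round the prover sends a bit $\sigma(x)$ for every vertex of $J$ and a bit $g(e)$ for every edge of $J$. The verifier checks that:
\begin{enumerate}[nosep]
\item $\sigma$ is equal on adjacent vertices of $J$, and $\sigma(x)=r(x)$ if $x$ is marked;
\item $\sum_{e\ni x}g(e)\equiv r(x)\pmod 2$ if $x$ is not marked.
\end{enumerate}
If every component has one marked vertex, the prover can always answer. It finds $g$ on a spanning tree of the component, working from the leaves toward the marked vertex. If a component has two marked vertices, the first check requires their bits to be equal. If a component has none, the second check requires its bits to sum to zero. Each of these events has probability $1/2$. Running the last two rounds $\ell$ times in parallel gives the lemma.
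\end{proof}

\paragraph{Remark.}
If identifiers are available, a leader constraint can instead be checked by giving each vertex the name of its marked vertex and its distance from it. Our schemes therefore also yield proof labeling schemes of size $O(\log n)$.

\subsection{Virtual Vertices and Pointers}

An \emph{extension} of a labeled graph $G$ is a labeled supergraph whose labels indicate which vertices and edges belong to $G$, and include their labels in $G$. The other vertices and edges are \emph{virtual}.

\begin{lemma}\label{lem:virtual}
For every scheme $\mathsf S$ and every $c$ there is a scheme $\mathsf S'$ with the following properties. If $\mathsf S$ accepts some $c$-congested extension of $G$, then $\mathsf S'$ accepts $G$. If $\mathsf S'$ accepts $G$, then $\mathsf S$ accepts some extension of $G$.
\end{lemma}
\begin{proof}
The prover describes a subgraph of $G^{(c)}$ whose edges are divided into \emph{internal} and \emph{external} edges. The components formed by the internal edges are the vertices of a graph $G'$, and the external edges are its edges. A leader constraint selects one leader in each component. Every internal edge is directed, a leader has no outgoing internal edge, and every other copy has exactly one. Thus every component is a tree directed toward its leader.

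We require that every copy $(v,1)$ is present and is a leader, and that the edge $(u,1)(v,1)$ over every edge $uv$ is external. Exactly these components and edges are labeled as belonging to $G$, with their original labels. The label of a vertex of $G'$, including its certificate for $\mathsf S$, is repeated throughout its tree. So $G'$ is an extension of $G$. Every $c$-congested extension can be described in this way. Give each $x$ its own copy of every vertex of $B_x$, with $(v,1)$ given to $v$. Connect these copies by a tree, and choose one external edge for each edge of the extension.

The local constraints of $\mathsf S$ are checked directly. A sum constraint is checked by writing partial sums along each tree. For a leader constraint on a subgraph of $(G')^{(c')}$, replace each vertex $(x,i)$ by a separate copy of the tree of $x$, and put its mark, if any, on the leader. Edges between copies of $x$ are placed at the leader. This gives an equivalent leader constraint on a subgraph of $G^{(cc')}$.
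\end{proof}

From now on we let the prover add virtual vertices and edges. For soundness they are arbitrary. For completeness we must exhibit hosts of bounded congestion.

A \emph{pointer} is a partial function $f$ on the vertices, specified by flagging at most one half-edge at each vertex $v$. The value $f(v)$ is the other end of that edge.

\begin{lemma}\label{lem:pointers}
Given finitely many pointers, a scheme can enforce the following.
\begin{enumerate}[nosep]
\item A given pointer has no cycles.
\item For fixed compositions $\omega,\omega'$ of pointers, $\omega(u)$ and $\omega'(v)$ are defined and equal whenever $u=v$ is a flagged vertex or $uv$ is a flagged directed edge.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, impose a leader constraint on the edges of the pointer, and mark the vertices at which it is undefined. For the second, the prover states which compositions of bounded length are defined at each vertex, and this is checked locally. Form a graph with a vertex $(v,\omega)$ whenever $\omega(v)$ is defined, join $(v,\omega\circ f)$ to $(f(v),\omega)$, and mark the vertices $(v,\mathrm{id})$. The component of $(v,\omega)$ has exactly one marked vertex, namely $(\omega(v),\mathrm{id})$. Now add an edge from $(u,\omega)$ to $(v,\omega')$ for each required equation. The leader constraint holds for the resulting graph if and only if all the equations hold.
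\end{proof}

\subsection{Graphs of Bounded Treewidth}

\begin{lemma}\label{lem:mso}
For every $k$ and every $\mathrm{CMSO}_2$ sentence $\varphi$ on labeled graphs there is a scheme with the following properties. Every connected graph that it accepts satisfies $\varphi$. It accepts every connected simple graph of treewidth at most $k$ that satisfies $\varphi$.
\end{lemma}
\begin{proof}
The prover adds the virtual edges of Lemma~\ref{lem:bp}, and gives the vertices \emph{names} in $[c]$ that form a proper coloring. It orients the edges along a perfect elimination order, so that the out-neighbors of each vertex form a clique. Let $f_i(v)$ be the out-neighbor of $v$ named $i$, and let $\prt(v)$ be its earliest out-neighbor. The scheme enforces that:
\begin{itemize}[nosep]
\item adjacent vertices have different names, and every edge is the $f_i$-edge of its tail, where $i$ is the name of its head; no other half-edges are flagged for $f_i$;
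\item $\prt$ has no cycles, and follows an outgoing edge at every vertex that has one;
\item $f_i(v)=f_i(\prt(v))$ whenever $f_i(v)$ is defined and $i$ is not the name of $\prt(v)$.
\end{itemize}
By induction from the roots, these conditions imply that every out-neighbor of $v$ is a proper ancestor of $v$ in the forest defined by $\prt$. So a connected input lies in a single tree. Let $G_v$ consist of the descendants of $v$, the original edges going out of them, and the out-neighbors of $v$. We regard the latter as named boundary vertices. We obtain $G_v$ by gluing together, along equally named vertices, the graphs $G_u$ of the children $u$ and the bounded graph formed by $v$, its out-neighbors and its original outgoing edges. We then give $v$ its label and remove it from the boundary.

By Courcelle's theorem \cite{Cou90}, graphs with boundary names in $[c]$ fall into finitely many classes that are compatible with these operations and determine the truth of $\varphi$. The classes form a commutative monoid under gluing. The prover writes the class of $G_v$ on $v$ and on the edge to its parent. A sum constraint and local constraints verify these classes, and the root checks that its class satisfies $\varphi$.
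\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mso}]
Treewidth at most $k$ is characterized by finitely many excluded minors \cite{RS20}, so it can be made part of $\varphi$. Apply Lemmas~\ref{lem:mso} and~\ref{lem:compile}.
\end{proof}

The graphs that arise below may be disconnected. We therefore work with the \emph{cone} of $G$, obtained by adding a specially labeled vertex $o$ adjacent to all others. A class $\mathcal C$ of graphs is \emph{tame} if for every palette and every pattern $\Pi$ there is a scheme such that:
\begin{itemize}[nosep]
\item if $G$ is a $\Pi$-free coloring of a graph in $\mathcal C$, then the cone of $G$ is accepted;
\item if the cone of \emph{any} colored graph $G$ is accepted, then $G$ is $\Pi$-free.
\end{itemize}
By Lemma~\ref{lem:mso}, classes of bounded treewidth are tame. The union of two tame classes is tame. The rest of the paper shows that the $K_h$-minor-free graphs are tame.

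\section{Layered Graphs}\label{sec:layered}

A \emph{layering} is a decomposition in which, for every $t\ne o$, the graph $G[V_t]$ is connected and $A_t$ lies in the margin of the parent of $t$. The \emph{depth} of a vertex is the distance from its node to $o$. The \emph{$L$-view} of $t$ is the subgraph induced by the margins of the descendants of $t$ at distance at most $L$ from $t$. An \emph{$s$-obstruction} is a $K_5$-minor or a $K_{3,3}$-minor in which every branch set has more than $s$ vertices.

A graph $G$ is \emph{$(f,s)$-layered} if it has a connected layering such that every $L$-view has treewidth at most $f(L)$, for all $L$, and $G-V_o$ has no $s$-obstruction. This section proves the following lemma.

\begin{lemma}\label{lem:layered}
For all $f$ and $s$, the class of $(f,s)$-layered graphs is tame.
\end{lemma}

We first prove the rerouting statements, which hold in every layering, and then describe the scheme.

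\subsection{Rerouting Models}

Let $K$ be a union of disjoint connected subgraphs, which we call the \emph{parts} of $K$. A model $M$ is \emph{taut} for $K$ if $M\cup K$ contains no model $M'$ of the same pattern, with the same branch vertices, such that $E(M')\setminus E(K)\subsetneq E(M)\setminus E(K)$. Every model $M$ can be replaced by a taut one inside $M\cup K$ without moving its branch vertices.

\begin{lemma}\label{lem:crossings}
For every $b$ there is $p=p(b)\ge2$ with the following property. Let $M$ be a taut model of size at most $b$, and let $B$ be its set of branch vertices. There do not exist $p$ disjoint paths in $M-B$ and $p$ parts of $K$ disjoint from $B$ such that each of the paths meets each of the parts.
\end{lemma}
\begin{proof}
The graph $\Lambda=M-B$ is a linkage with at most $b$ paths. In $\Lambda\cup(K-B)$, delete the components that avoid $\Lambda$ and contract the edges common to $\Lambda$ and $K$. Then, as long as possible, contract an edge of $K$ that has exactly one end on the linkage. Call the resulting simple graph $J$. The image $\bar\Lambda$ of $\Lambda$ is a linkage that spans $J$, and none of its edges comes from $K$. Any other linkage in $J$ with the same pairs of ends omits an edge of $\bar\Lambda$. It would lift to a linkage in $\Lambda\cup(K-B)$ that can replace $\Lambda$ in $M$, contrary to tautness. So $\bar\Lambda$ is vital, and $\tw(J)$ is bounded by Theorem~\ref{thm:vital}.

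Suppose that the paths and parts exist. The parts have disjoint images in $J$. Each vertex of $J$ contains a single subpath of $\Lambda$, and this subpath meets at most one part. It therefore contains none of the $p$ paths, and so meets at most two of them. Consider all unions of the image of a path with the image of a part. These sets are connected and pairwise intersecting, so every tree decomposition of $J$ has a bag that meets all of them. A set of fewer than $p/2$ vertices misses a path and a part. Hence $\tw(J)\ge p/2-1$, which is false for large $p$.
\end{proof}

\paragraph{Zones and strands.}
A \emph{zone} of length $z$ in a layering is a downward path of nodes $y=t_1,\dots,t_{z+1}=x$ with $y\ne o$. Write $Y_i=V_{t_i}$, and let $Y_0$ be the margin of the parent of $y$. The \emph{level} of a vertex is the largest $i$ such that it lies in $C_{t_i}$, or $0$ if there is none. Every edge between different levels joins $Y_i$ to $Y_{i+1}$ for some $i$. A model is \emph{clear} in the zone if it has no branch vertex on levels $1,\dots,z$, and is taut for some $K$ whose parts include $G[Y_1],\dots,G[Y_z]$.

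Let $M$ be clear, and let $I\subseteq[z]$ be an interval. Each component of the restriction of $M$ to the levels in $I$ is a path that is left by exactly two edges of $M$. It is a \emph{strand} of $I$ if one of these edges goes to a smaller level and the other to a larger level. We direct strands from the former edge to the latter. A strand of $I$ meets $Y_i$ for every $i\in I$.

\begin{lemma}\label{lem:strands}
Let $p=p(b)$, $m\ge3$ and $\lambda\ge p$. Let $M$ be a model of size at most $b$ that is clear in a zone of length at least $\lambda m^p$. There is an interval $I$ with fewer than $p$ strands, divided into $m$ consecutive \emph{blocks} of equal length at least $\lambda$, such that:
\begin{enumerate}[label=\textup{(S\arabic*)},nosep]
\item every vertex of $M$ in blocks $2,\dots,m-1$ lies on a strand of $I$;
\item on each strand of $I$, the vertices in block $j$ precede the vertices in blocks $j+2,\dots,m$.
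\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:crossings}, an interval of length at least $p$ has fewer than $p$ strands. Start with an interval of length $\lambda m^p$ and divide it into $m$ equal blocks. If some block has more strands than the interval, continue with that block. This happens at most $p-1$ times. Every strand of the final interval $I$ contains a strand of each block. It therefore contains exactly one, and the blocks have no other strands. A violation of (S1) would give another strand of block $1$ or block $m$. A violation of (S2) would give another strand of block $j+1$.
\end{proof}

The next lemma limits how far a model can descend below its branch vertices.

\begin{lemma}\label{lem:depth}
For all $b$ and $s$ there is $D$ with the following property. Let $M$ be a model of size at most $b$ that is clear in a zone of length $D$ from $y$ to $x$. If $M$ meets $C_x$ and has no branch vertex in $C_y$, then $M[C_y]\cup G[Y_1]\cup\dots\cup G[Y_D]$ contains an $s$-obstruction.
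\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:strands} with $\lambda=p+s$, $m=2^{p^2+1}+5$ and $D=\lambda m^p$. Let $P_1,\dots,P_q$ be the strands. Every component and every cycle of $M$ contains a branch vertex. So $q>0$, and if we follow $M$ beyond the last vertex of a strand, the next strand that we meet is a different one, entered at its last vertex. This groups the strands into \emph{pairs}.

For each even $j<m$, choose a level $i$ in block $j$. Let $B^j_\alpha$ be the vertex set of the subpath of $P_\alpha$ from its first to its last vertex in block $j$. By (S1), each component of $G[Y_i]-V(M)$ is adjacent in $G[Y_i]$ to some $B^j_\alpha$. Add the component to one such set. The sets $B^j_\alpha$ are connected and have more than $s$ vertices each. By (S2) they are pairwise disjoint, and each strand visits its sets in order of $j$. Let $\tau_j$ be the graph on $[q]$ in which $\alpha$ and $\beta$ are adjacent if an edge of $G[Y_i]$ joins $B^j_\alpha$ to $B^j_\beta$. It is connected.

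No pair is an edge of $\tau_j$. Otherwise $G[Y_i]$ would contain a path between two paired strands that is internally disjoint from $M$. It would bypass a subpath of $M$ that has no branch vertex and contains an edge between two of the levels $1,\dots,D$. Such an edge is not in $K$, so this contradicts tautness.

There are even indices $2<j<j'$ with $\tau_j=\tau_{j'}$. Let $U_0=\bigcup_\alpha B^2_\alpha$. Suppose first that some $\alpha$ has three neighbors $\beta$ in $\tau_j$. Their three sets $B^j_\beta$ form one side of a $K_{3,3}$-minor. The other side consists of $U_0$, $B^j_\alpha$ and $\bigcup_\gamma B^{j'}_\gamma$, and the missing connections run along the strands.

Otherwise $\tau_j$ has a Hamiltonian path, and we number the strands along it. Take a pair whose numbers are closest. Some number lies strictly between them, and its partner lies outside them. So there are $\alpha_1<\alpha_2<\alpha_3<\alpha_4$ such that $\{\alpha_1,\alpha_3\}$ and $\{\alpha_2,\alpha_4\}$ are pairs. Divide $[q]$ into four intervals, the $r$-th containing $\alpha_r$. Let $U_r$ and $U'_r$ be the unions of the sets $B^j_\alpha$ and $B^{j'}_\alpha$, respectively, over the $r$-th interval. The five sets
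\[
U_0\cup U_1\cup U'_1,\qquad U'_2,\qquad U'_3,\qquad U_4\cup U'_4,\qquad U_2\cup U_3
\]
give a $K_5$-minor. The paths of $M$ that join the two pairs connect $U'_1$ to $U'_3$ and $U'_2$ to $U'_4$. All other connections, within and between the five sets, come from the Hamiltonian path or run along strands.
\end{proof}

The last rerouting lemma compares models in different graphs. These graphs share the zone, and may differ only in the vertices of $C_x\setminus V_x$ and the edges inside $C_x$.

\begin{lemma}\label{lem:exchange}
Fix a palette. For every $b$ and all sufficiently large $z$ there is $\nu$ with the following property. Any family of models of size at most $b$ that are clear in a common zone of length $z$ from $y$ to $x$ can be divided into at most $\nu$ classes as follows. If $M$ and $M'$ are in the same class, then they have the same pattern, and the graph of $M'$ contains a model $M''$ of this pattern with
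\[
M''-C_y=M-C_y\qquad\text{and}\qquad M''[C_x]=M'[C_x].
\]
A vertex of the pattern that $M$ represents outside $C_y$ has the same representative in $M''$. Every other vertex of the pattern is represented in $C_x$, as in $M'$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:strands} to every model, with $\lambda=p$ and $m=4(p!)^3+2$. First group the models by their pattern, their interval $I$ and their number $q$ of strands. Number the strands of each model.

\emph{Switches.} Let $P$ and $Q$ be the systems of strands of two models in one group, and let $j<m$ be even. Let $a_j(P)$ be the set of first vertices of the strands of $P$ in block $j$, and let $b_j(Q)$ be the set of last vertices of the strands of $Q$ in block $j$. Consider the union of:
\begin{itemize}[nosep]
\item the graphs $G[Y_i]$ for $i$ in block $j$;
\item the subpath of each strand of $P$ from $a_j(P)$ to its first vertex on the last level of the block;
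\item the subpath of each strand of $Q$ from its last vertex on the first level of the block to $b_j(Q)$.
\end{itemize}
Each of these subpaths meets each of these sets $Y_i$. A set of fewer than $q$ vertices misses a subpath from $P$, a subpath from $Q$ and some $Y_i$. By Menger's theorem, the union contains $q$ disjoint paths from $a_j(P)$ to $b_j(Q)$. Call them a \emph{switch} from $P$ to $Q$ at $j$. A switch induces a permutation of $[q]$. By (S2), outside block $j$ it uses only vertices of $P$ in block $j-1$ that come after $a_j(P)$, and vertices of $Q$ in block $j+1$ that come before $b_j(Q)$.

Switches at different even blocks can be concatenated. Suppose that one switch leads to $Q$ at $j$, and the next leaves $Q$ at $j'>j$. Follow $Q$ from $b_j(Q)$ to $a_{j'}(Q)$. The interiors of these subpaths lie strictly between blocks $j$ and $j'$. In those blocks the first switch uses only earlier vertices of the strands of $Q$, and the second only later ones. So the paths remain disjoint.

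\emph{The classes.} In each group, fix the strands $R$ of one model as a reference. For each model, with strands $P$, and each even $j<m$, fix switches from $P$ to $R$ and from $R$ to $P$ at $j$. Let $\pi_j$ and $\sigma_j$ be their permutations. Put two models in the same class if they agree on the following:
\begin{itemize}[nosep]
\item all the permutations $\pi_j$ and $\sigma_j$;
\item which vertices of the pattern are represented in $C_x$;
\item for each edge of the pattern, the sequence of strand numbers along its path.
\end{itemize}
The number of classes is bounded.

Let $M$ and $M'$ be in one class, with strands $P$ and $P'$. There are $2(p!)^3$ even indices $j<m$, so $2\,q!$ of them have the same pair $(\pi_j,\sigma_j)=(\pi,\sigma)$. Start along $P$, and at these blocks switch alternately to $R$ and back to $P$. At the last of them, switch from $R$ to $P'$ instead, and follow $P'$ to the end. Since $(\sigma\pi)^{q!}$ is the identity, we get disjoint paths from the first vertex of $P_\alpha$ to the last vertex of $P'_\alpha$, for all $\alpha\in[q]$. They use only vertices of $P$ in block $1$, and only vertices of $P'$ in block $m$.

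By (S1), deleting the strands splits $M$ into an upper part that reaches no further than block $1$, and a lower part that starts no earlier than block $m$. The same holds for $M'$. Join the upper part of $M$ to the lower part of $M'$ by the new paths. The two models use their strands in the same way, so the result is the required model $M''$.
\end{proof}

\subsection{The Scheme}

We now prove Lemma~\ref{lem:layered}. Let $\Pi$ have size $\delta\ge1$. Set $p=p(\delta)$ and $b=\delta+4p$. Choose $z>p(b)+b$ and $\nu$ as in Lemma~\ref{lem:exchange} for this $b$, and choose $D$ as in Lemma~\ref{lem:depth} for $\delta$ and $s$. Let
\[
w=p+z,\qquad L=(\delta+3)w+D .
\]
Write $W_t$ for the $L$-view of $t$.

\paragraph{Gadgets.}
A node is \emph{special} if its depth is a multiple of $w$ and at least $2w$. A \emph{gadget} at a special node $x$ is a colored graph on $V_x$ and some \emph{private} vertices, in which every edge has a private end. The prover supplies a layering and $\nu$ gadgets at every special node.

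A \emph{configuration} $\kappa$ chooses at most $\delta$ special nodes, none of them an ancestor of another, and one gadget at each. The graph $G^\kappa$ is obtained by deleting $C_x\setminus V_x$ and adding the chosen gadget, for every chosen $x$. Its private vertices count as members of $C_x$ and have the depth of $x$. We define $W_t^\kappa$ in the same way when the chosen nodes lie in the view. The preceding lemmas use only the levels of a zone, so they apply to these graphs too.

The verifier checks three conditions.
\begin{enumerate}[label=(V\arabic*)]
\item For every $t\ne o$, the view $W_t$ has no $s$-obstruction.
\item For every configuration $\kappa$ in $W_o$, the graph $W_o^\kappa$ is $\Pi$-free.
\item Let $x$ be special, and let $y$ and $t$ be its ancestors at distances $z$ and $w$. Let $\kappa$ be a configuration of proper descendants of $x$ in $W_t$. Let $F$ be a model in $W_t^\kappa$ of a pattern of size at most $b$, with all branch vertices in $V_t\cup C_x$. Then there are a configuration $\gamma$ that chooses exactly the node $x$ and a model $F'$ of the same pattern in $W_t^\gamma$, such that $V(F')\setminus C_y\subseteq V(F)$, the branch vertices in $V_t$ are unchanged, and the other branch vertices lie in $C_x$.
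\end{enumerate}

\paragraph{Committing to the layering.}
The prover adds a virtual vertex, called a \emph{hub}, for each node other than the root. The cone vertex $o$ is the hub of the root, and we identify nodes with their hubs. A pointer $\prt$ on the hubs has no cycles and is undefined only at $o$. A pointer $\hub$ maps every vertex of $G$ to a hub. Every edge $uv$ of $G$ must satisfy $\hub(u)=\hub(v)$ or, in one of its two directions, $\hub(u)=\prt(\hub(v))$.

Each hub $t\ne o$ points to a vertex $\lead(t)$ of $G$ with $\hub(\lead(t))=t$. We impose a leader constraint on the edges inside non-root margins, in which a marked vertex $v$ must satisfy $v=\lead(\hub(v))$. So these margins are nonempty and connected, and the pointers describe a layering. All these requirements can be enforced by Lemma~\ref{lem:pointers}. Every vertex also receives its depth modulo $w(L+2)$ and the minimum of its depth and $L+2$. These values are checked along the pointers.

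Private vertices are virtual. Each has an index in $[\nu]$ and points to a special hub. The ends of a gadget edge must have the same hub, and the same index if both are private.

\paragraph{Checking the views.}
The \emph{extended view} of $t$ consists of the hubs at most $L$ steps below $t$, the vertices that point to them, and the original, gadget and pointer edges between these vertices. It is connected. Each of (V1)--(V3) is expressed by a fixed $\mathrm{CMSO}_2$ sentence about extended views. Indeed, a configuration is a bounded tuple of hubs and indices, there are finitely many patterns to consider, and a model is a bounded tuple of vertices and edge sets.

For $1\le i\le L+2$, delete all vertices whose depth is less than $i$ or is congruent to $i-1$ modulo $L+2$, and keep only edges of the three kinds above. The components are the extended views of the non-root nodes whose depth is congruent to $i$. So $L+2$ applications of Lemma~\ref{lem:mso}, and one more for the root, check (V1)--(V3). The treewidth bound used in these applications is established in the completeness proof.

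\paragraph{Soundness.}
Suppose that (V1)--(V3) hold and $G$ has a model of $\Pi$. Consider all pairs $(\kappa,M)$ such that $M$ is a model of $\Pi$ in $G^\kappa$ with a branch vertex in $C_x$ for every chosen node $x$. There is such a pair with $\kappa$ empty. Choose a pair that minimizes the sum of the depths of the branch vertices. We may assume that $M$ is taut for the graphs $G[V_t]$, $t\ne o$, that are present in $G^\kappa$. Let $d$ be the largest depth of a branch vertex. Every chosen node has depth at most $d$.

We claim that all vertices of $M$ have depth at most $d+D$. Otherwise, let $x$ be the node of a deepest vertex of $M$, and let $y$ be its ancestor at distance $D$. The subtree of $y$ contains no branch vertex and no chosen node, and $M[C_y]\subseteq W_y$. Lemma~\ref{lem:depth} then contradicts (V1).

By the claim and (V2), we have $d>(\delta+3)w$. Take the node of a deepest branch vertex. Let $x_0,x_1,\dots,x_{\delta+1}$ be its lowest proper ancestors whose depths are multiples of $w$, listed upward. All of them are special. One of the $\delta+1$ disjoint sets $C_{x_{i+1}}\setminus C_{x_i}$ contains no branch vertex. Put $x=x_i$ and $t=x_{i+1}$, and let $y$ be as in (V3). The depth of $t$ is at least $d-(\delta+2)w$. So $M[C_t]$ lies in the view of $t$, modified at the chosen nodes below $t$, and these nodes are proper descendants of $x$.

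Let $F$ be the union of the components of $M[C_t]$ that meet $C_y$. A \emph{port} is a vertex of $F$ that has a neighbor in $M$ outside $C_t$. Ports lie in $V_t$. After the branch vertices are deleted from $F$, each port is an end of a path. This path meets $C_y$, because it is either a whole component of $F$ or adjacent to a branch vertex in $C_x$. It therefore meets the $p+1$ margins from $t$ to $y$. By Lemma~\ref{lem:crossings} there are fewer than $p$ such paths, and so fewer than $2p$ ports. Promoting the ports makes $F$ a model of size at most $b$.

Let $\gamma$ and $F'$ be given by (V3). The rest of $M$ avoids $C_y$, and outside $C_y$ the model $F'$ uses only vertices of $F$. So replacing $F$ by $F'$ gives a model of $\Pi$. It lies in $G^{\kappa'}$, where $\kappa'$ is obtained from $\kappa$ by replacing the choices below $x$ by $\gamma$. All its branch vertices in $C_x$ now have the depth of $x$, and the others have not moved. This contradicts the choice of $(\kappa,M)$.

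\paragraph{Completeness.}
Let $G$ be $\Pi$-free and $(f,s)$-layered. Then (V1) holds. We construct the gadgets from the bottom up. Every gadget at $x$ will be \emph{realizable}, meaning that $G[C_x]$ contains a model of it in which the vertices of $V_x$ represent themselves. A model of $\Pi$ in any $G^\kappa$ would then give one in $G$, so (V2) will hold.

Fix $x,y,t$ as in (V3). Consider all pairs $(\kappa,F)$ in that condition for which $F$ is taut for the margins of $W_t^\kappa$ inside $C_y$. These models are clear in the zone from $y$ to $x$. Divide them into classes by Lemma~\ref{lem:exchange}, and pick a representative $(\kappa,F)$ of each class. Delete from $F[C_x]$ the edges inside $V_x$. Cut the rest into paths, called \emph{arcs}, at the branch vertices and the vertices of $V_x$. An arc is \emph{plain} if both its ends are in $V_x$ and it avoids $C_{x'}$ for every node $x'$ chosen by $\kappa$.

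Only boundedly many arcs are not plain. At most $2b$ arcs end at a branch vertex. An arc with both ends in $V_x$ that meets a chosen $C_{x'}$ meets all the margins strictly between $x$ and $x'$. There are at least $w-1$ of these margins, and at least $p(b)$ of them contain no branch vertex. By Lemma~\ref{lem:crossings}, applied to the interiors of the arcs, each $x'$ accounts for fewer than $p(b)$ arcs.

The gadget of the class consists of $V_x$, the branch vertices in $C_x$ and the arcs, with private copies in place of all vertices outside $V_x$. Each arc that is not plain and has more than two edges is shortened to two edges. Only the copies of branch vertices keep their colors. This gadget is realizable because the gadgets of $\kappa$ are. If there are fewer than $\nu$ classes, we add edgeless gadgets. To verify (V3) for a given model, first make it taut, which adds no vertex outside $C_y$. Then apply Lemma~\ref{lem:exchange} to it and the representative of its class, and replace the part in $C_x$ by its copy in the gadget.

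It remains to choose hosts in the cone. The view $W_t$ is connected for $t\ne o$, and we host the hub $t$ on all of it. A private vertex on a plain arc of a gadget at $x$ is hosted on its original, which lies in $W_x$. The boundedly many other private vertices at $x$ are hosted on all of $W_x$. A vertex lies in at most $L+1$ views, so the congestion is bounded. Apart from $o$, the extended view of $t$ lies in an extension of bounded congestion of the $2L$-view of $t$. Its treewidth is therefore bounded. This completes the proof of Lemma~\ref{lem:layered}.\qed

\section{Almost-Embedded Graphs}\label{sec:surface}

Let $\mathcal N(a,s)$ be the class of graphs $G$ obtained as follows. Take a subgraph of an $a$-almost-embedded graph $\Gamma$. Add any number of disjoint, pairwise non-adjacent sets of at most $s$ new vertices, called \emph{cells}, such that the neighbors of each cell form a clique in $\Gamma$. The edges inside a cell are arbitrary. This class is closed under subgraphs. For a class $\mathcal C$, let $\mathcal C^{+k}$ consist of the graphs that belong to $\mathcal C$ after at most $k$ vertices are deleted.

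\begin{lemma}\label{lem:surface}
For all $a$, $s$ and $k$, the class $\mathcal N(a,s)^{+k}$ is tame.
\end{lemma}

This follows from Lemma~\ref{lem:layered} and Lemmas~\ref{lem:apex} and~\ref{lem:peel} below.

\begin{lemma}\label{lem:apex}
If $\mathcal C$ is tame, then so is $\mathcal C^{+k}$.
\end{lemma}
\begin{proof}
The prover numbers the vertices of the deleted set $A$, and a sum constraint at $o$ ensures that no number is used twice. It writes the same description of the colored graph $G[A]$ on all vertices. Every vertex outside $A$ that is adjacent to the $i$-th vertex of $A$ gets a new color $i$. Local constraints ensure that this information omits no color in $A$ and no edge incident with $A$.

Call a pattern over the enlarged palette \emph{dangerous} if adding the described graph to it, with its $i$-th vertex joined to all vertices of color $i$, creates a graph with a model of $\Pi$. If the information is exact and $G-A$ has a model of a dangerous pattern, then $G$ has a model of $\Pi$. Conversely, take a model of $\Pi$ in $G$, promote its vertices in $A$ and their neighbors in the model, and delete $A$. What remains is a model of a dangerous pattern of bounded size. It therefore suffices to run the scheme for $\mathcal C$ on the cone of $G-A$, once for each dangerous pattern up to that size.
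\end{proof}

The construction of the layering needs one bound on treewidth.

\begin{lemma}\label{lem:thin}
Let $J$ be a connected graph of Euler genus at most $a$, and let $Z$ be the union of at most $m$ shortest paths that start at a common vertex. The vertices within distance $r$ of $Z$ induce a graph whose treewidth is bounded in terms of $a$, $m$ and $r$.
\end{lemma}
\begin{proof}
The induced graph $J'$ is connected. It has a path decomposition whose $i$-th bag consists of its vertices at distance $i$ or $i+1$ in $J$ from the common vertex. Each bag is covered by $m(2r+2)$ balls of radius $r$ in $J'$ with centers on $Z$. Having such a path decomposition is preserved by contraction. Suppose that $J'$ contracts to the graph of Theorem~\ref{thm:contraction} for some $k$. The vertices at distance more than $2r$ from its boundary contain a grid of side $k-4r-2$. A ball of radius $r$ meets this grid in at most $(4r+1)^2$ vertices. So the grid has bounded pathwidth. This bounds $k$, and hence $\tw(J')$.
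\end{proof}

\begin{lemma}\label{lem:peel}
For all $a$ and $s$ there is $f$ such that every graph in $\mathcal N(a,s)$ is $(f,s)$-layered.
\end{lemma}
\begin{proof}
We may assume that the cells are connected. By adding isolated vertices, we may also assume that $\Gamma_0$ is nonempty and $V(\Gamma)\subseteq V=V(G)$. Call the vertices of $\Gamma_0$ \emph{surface vertices}. For $U\subseteq V$, let $\Gamma_U$ be the subgraph of $\Gamma_0$ on the surface vertices in $U$ that keeps an edge if it belongs to $G$, or if its ends are adjacent to a common cell contained in $U$.

\emph{Cutting the surface.} Start from the drawing of $\Gamma_V$. In the disk of each vortex, draw a path through the vertices $v_1,v_2,\dots$ and a \emph{center} adjacent to all of them. Next, place in each face a new vertex adjacent to all vertices on its boundary. Then add vertices and edges until the graph is connected and all faces are disks. Call the result $J$, and take a breadth-first search tree in it. By the tree--cotree decomposition \cite{Epp03}, this tree and at most $a$ further edges cut the surface into an open disk. This remains true when leaves are pruned. Hence there is a connected subgraph $Z$ of $J$ that contains all centers, whose complement is an open disk, and whose vertex set is the union of at most $3a+1$ shortest paths from the root. We regard graphs drawn in this disk as plane graphs. Their \emph{outer face} is the face that contains $Z$.

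\emph{The layering.} The root margin $V_o$ consists of the vertices of $\Gamma$ that lie in $Z$ or in a vortex, the cells adjacent to these vertices, and the cells without neighbors. Once $V_t$ is defined, create a child $t'$ with $C_{t'}=U$ for each component $U$ of $G[C_t\setminus V_t]$. Its margin consists of the vertices on the outer face of $\Gamma_U$ and the cells in $U$ adjacent to them.

A cell is removed together with its first neighbor to be removed. So every cell in $U$ has all its neighbors in $U$, and $\Gamma_U$ is nonempty and connected. The boundary of its outer face is connected, and each edge on this boundary is an edge of $G$ or can be replaced by a path through a cell of $V_{t'}$. Hence $G[V_{t'}]$ is connected.

We prove the following by induction on the depth of $t'$.
\begin{quote}
$(\ast)$ If $u\in U$ has a neighbor in $G$ outside $U$, then some edge of $\Gamma_V$ leaves $u$ into the outer face of $\Gamma_U$ and ends in the parent margin $V_t$. In particular, $u\in V_{t'}$.
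\end{quote}
By induction the neighbor lies in $C_t$, and hence in $V_t$. The vertex $u$ is a surface vertex and lies in no vortex. Let $u'$ be the neighbor or, if the neighbor lies in a cell, a neighbor of that cell in $V_t$. Then $uu'$ is an edge of $\Gamma_V$. If $t=o$, then $u'$ lies in $Z$ or is adjacent to a center. Otherwise $u'$ is on the outer face of $\Gamma_{C_t}\supseteq\Gamma_U$. In both cases $u'$ lies in the outer face of $\Gamma_U$, which proves $(\ast)$. It follows that we have a connected layering.

\emph{No obstruction.} A connected set of more than $s$ vertices of $G-V_o$ contains a surface vertex. If it meets a cell, then it contains a neighbor of that cell. The neighbors of each cell outside $V_o$ form a clique in the plane graph $\Gamma_{V\setminus V_o}$. So restricting the branch sets of an $s$-obstruction to surface vertices would give a $K_5$-minor or a $K_{3,3}$-minor of a plane graph, which is impossible.

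\emph{Treewidth of the views.} Let $t'$, $t$ and $U$ be as above, and let $v$ be a surface vertex of $V_{t'}$. Suppose that $U$ is not a component of $G$. Starting from $v$, walk along the outer face of $\Gamma_U$ to the first corner at which an edge of $\Gamma_V$ enters this face. Such a corner exists by $(\ast)$. Its vertex $u$ shares a face with $v$ in the drawing to which the face vertices were added. Also $u$ has a neighbor in $G$ outside $U$, so $(\ast)$ applies to it. Thus $v$ is within distance $3$ in $J$ of a surface vertex of $V_t$. If $U$ is a component of $G$, then all surface vertices of $V_{t'}$ are adjacent to a single face vertex.

It follows that the surface vertices in the $L$-view of $t'$ are within distance $3(L+1)$ of a connected set of $J$ that avoids $U$. For $t\ne o$, take the surface vertices of $V_t$. For $t=o$, take these vertices together with $Z$, or take the face vertex. Contract this set, and apply Lemma~\ref{lem:thin} to the resulting single vertex. This shows that the surface vertices of the view induce a subgraph of $\Gamma_V$ of bounded treewidth. The cells are attached to cliques of this subgraph, so they increase the treewidth by at most $s$.

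Finally, consider the $L$-view of $o$. Components of $G$ that avoid $V_o$ are covered by the previous paragraph. All other surface vertices of the view are within distance $3L+1$ of $Z$. Lemma~\ref{lem:thin} gives a tree decomposition of bounded width of this neighborhood of $Z$ in $J$. Whenever a bag contains the vertex $v_j$ of a vortex, add the $j$-th bag of that vortex to it. The result is a tree decomposition, because $v_1,v_2,\dots$ is a path in $J$. Its width is bounded, and the cells are added as before.
\end{proof}

\section{Minor-Closed Families}\label{sec:gluing}

In this section we combine the torsos of Theorem~\ref{thm:structure} to prove the following.

\begin{lemma}\label{lem:minorfree}
For every $h$, the class of $K_h$-minor-free graphs is tame.
\end{lemma}

We first derive the remaining theorems from it.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:pattern}]
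The cone of a connected graph is a $2$-congested extension of it. The prover adds the cone vertex and a pointer to it from every vertex, and the scheme requires that adjacent vertices point to the same virtual vertex. So any scheme for cones can be run on the network.

Let $\mathcal F$ be minor-closed. If it contains all graphs, there is nothing to prove. Otherwise its members exclude some $K_h$. By the graph minor theorem \cite{RS20}, there are finitely many patterns such that a graph is in $\mathcal F$ if and only if it is free of all of them. The schemes that Lemma~\ref{lem:minorfree} gives for these patterns together accept exactly the connected members of $\mathcal F$. For Theorem~\ref{thm:pattern}, use $\Pi$ and the patterns that characterize $K_h$-minors. In both cases Lemma~\ref{lem:compile} gives the protocol.
\end{proof}

\subsection{Gluing Along Small Separators}

A connected decomposition is \emph{$c$-guided} if its completion is a $c$-congested extension of $G$, and the vertices can be given \emph{names} in $[c]$ that are distinct within each adhesion. An \emph{$s$-piece} at a node $t$ is any graph obtained as follows. Take $G[V_t\cup A_t]$ and delete the edges inside $A_t$. Then, for each child $t'$, add a set of at most $s$ new vertices whose neighbors lie in this set and in $A_{t'}$.

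\begin{lemma}\label{lem:glue}
Fix $c$, and let $\mathcal P_0,\mathcal P_1,\dots$ be tame classes. Suppose that every graph in a class $\mathcal C$ has a $c$-guided decomposition whose $s$-pieces belong to $\mathcal P_s$ for all $s$. Then $\mathcal C$ is tame.
\end{lemma}
\begin{proof}
Let $\Pi$ have size $\delta$. A \emph{rooted graph} is a colored graph with pairwise non-adjacent roots that have distinct names in $[c]$. We give the root named $i$ a single new color $i$. The \emph{folio} of a rooted graph is the set of patterns of size at most $\delta+2c$ that have a model in it. There are finitely many folios. For each of them fix one rooted graph with that folio, called a \emph{substitute}. Let $s$ bound the number of vertices in a substitute.

We use the following replacement property. Let $P$ and $R$ have the same root names, and let the folio of $P$ be contained in that of $R$. Glue $P$ to a colored graph by identifying its roots with distinct vertices, which keep their colors. If the result has a model of $\Pi$, then so does the graph in which $R$ is glued instead. To see this, promote the roots that lie on the model. The portion of the model in $P$, including these roots, is a model of a pattern in the folio of $P$. Replace it by a model of that pattern in $R$.

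\emph{The certificate.} Working from the bottom up, the prover defines the piece $P_t$ by gluing the substitute $R_{t'}$ to $A_{t'}$ for every child $t'$. The roots of $P_t$ are the vertices of $A_t$, and $R_t$ is the substitute with the same folio as $P_t$. If $G$ is $\Pi$-free, then so is $P_o$, by the replacement property. The prover makes the pieces disjoint by using virtual copies of their roots.

As in Section~\ref{sec:layered}, there is a tree of hubs with root $o$ and pointer $\prt$. Every other vertex has a pointer $\hub$ to the node whose piece contains it. The label of a hub $t\ne o$ specifies $R_t$. Some edges are flagged as \emph{piece edges}, and their ends must have the same hub. The scheme enforces the following by Lemma~\ref{lem:pointers}.
\begin{enumerate}
\item For each root name $i$ of $R_t$, and for no other name, $t$ points to a vertex $\adh_i(t)$ of $G$ named $i$ and to a virtual vertex $\cp_i(t)$ with color $i$ and hub $t$. Every vertex $v$ with the new color $i$ satisfies $v=\cp_i(\hub(v))$. The hub $o$ has no such pointers.
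\item Either $\hub(\adh_i(t))=\prt(t)$, or $\adh_i(t)=\adh_i(\prt(t))$. The \emph{$i$-th attachment} of $t$ is $\adh_i(t)$ in the first case and $\cp_i(\prt(t))$ in the second.
\item Every edge of $G$ is a piece edge, or has ends $u,v$ such that $v=\adh_i(\hub(u))$ for some $i$. In the latter case $u$ points along a piece edge to $\cp_i(\hub(u))$.
\item For the $j$-th non-root vertex of $R_t$, the hub $t$ points to a virtual vertex that has the same colors, carries the index $j$, points back to $t$, and has hub $\prt(t)$. Pointers along piece edges show that these vertices and the attachments of $t$ contain all the edges of $R_t$.
\end{enumerate}
The piece edges and the edges of $\hub$ form the disjoint cones of the pieces. On the cone of $P_t$, $t\ne o$, we run the scheme for $\mathcal P_s$ for every pattern of size at most $\delta+2c$ that is not in the folio of $R_t$. On the cone of $P_o$ we run it for $\Pi$.

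\emph{Soundness.} Start with $G$ and process the nodes $t\ne o$ from the bottom up. At $t$, delete the vertices of $G$ with hub $t$ and the non-root vertices of the substitutes of its children, and glue $R_t$ to the vertices $\adh_i(t)$. These vertices are distinct, and by item~2 their hubs are proper ancestors of $t$. By items~2--4, the deleted vertices have no other remaining neighbors, and the deleted part is a subgraph of $P_t$. The folio of $P_t$ is contained in that of $R_t$. So if $G$ has a model of $\Pi$, then every step preserves the existence of one. The final graph is a subgraph of $P_o$, which is $\Pi$-free.

\emph{Completeness.} It suffices to find hosts in the cone of the completion. For $t\ne o$, host on $V_t$ the hub $t$, the copies $\cp_i(t)$ and the non-root vertices of $R_t$. This is valid by Observation~\ref{obs:connected}, and the congestion is at most $c+s+2$.
\end{proof}

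\subsection{Obtaining a Guided Decomposition}

\begin{lemma}\label{lem:coarsen}
Let $k\ge1$, and let $T$ be a connected decomposition of $G$ whose adhesions have size at most $k$. The nodes of $T$ can be partitioned into subtrees, called \emph{clusters}, such that merging each cluster into one node gives a connected decomposition with the following properties. Its completion is a $(2k^4+k^2+1)$-congested extension of $G$. Every $s$-piece $P$ of it has a vertex set $X$ such that:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item every component of $P-X$ is a subgraph of an $s$-piece of $T$;
\item the graph obtained from $P[X]$ by turning the neighborhood of each such component into a clique has treewidth less than $3k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The root is a cluster by itself, and the other clusters are built from the top down. The top node $r$ of a cluster has a multiset of at most $2k^4+k^2$ \emph{requests}. A request is a pair of distinct vertices of $A_r$ that must be joined through $C_r$. The multiset consists of the requests inherited from above and one \emph{own} request for each pair in $A_r$. If it is empty, the cluster is $\{r\}$.

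\emph{Routing.} Otherwise, let $\{u,v\}$ be a most frequent request, and let $F$ be $G[C_r\cup\{u,v\}]$ without the edge $uv$. The cluster $\Theta$ consists of the descendants $t$ of $r$ for which $C_t$ separates $u$ from $v$ in $F$. It is a subtree containing $r$. Its \emph{frontier} consists of the nodes outside $\Theta$ whose parent is in $\Theta$.

Contract $C_t$ for every frontier node $t$. No contracted vertex separates $u$ from $v$. Apply the max-flow min-cut theorem with capacity $1$ on the contracted vertices and capacity $2$ on the others. It gives two $u$--$v$ paths with no contracted vertex in common. Divide the copies of $\{u,v\}$ evenly between these paths, and route every other request along an arbitrary path through the contracted $C_r$. A path that visits the contracted vertex $C_t$ passes to $t$ a request for its two neighbors on the path.

If $r$ has more than $2k^4$ requests, then $\{u,v\}$ occurs at least $2k^2$ times, and each frontier node is avoided by at least $k^2$ of these copies. So in all cases a frontier node inherits at most $2k^4$ requests, and we can continue from it.

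In the end, every own request is expanded into a path of $G$. A vertex in the margin of a cluster is an interior vertex of at most one such path for each request at the top of the cluster. Add the interior of each path to the host of one of its ends. This gives the bound on the congestion.

\emph{The pieces.} For a piece $P$ at a cluster $\Theta$, let $X=\bigcup_{t\in\Theta}A_t$. If $\Theta$ is a single node, (i) and (ii) are immediate, so let $r,u,v,F$ be as above. Replace the new vertices that $P$ has for a frontier node $t$ by the connected set $C_t$. This maps each component of $P-X$ into a component $S$ of $G[C_r]-X$, and loses none of its neighbors. For each $t\in\Theta$, the set $S$ is contained in $C_t$ or disjoint from it, since $A_t\subseteq X$. Let $t\in\Theta$ be lowest with $S\subseteq C_t$. Then $S$ lies in the union of $V_t$ and the sets $C_{t'}$ of the frontier children $t'$ of $t$. This proves (i). It also shows that the neighbors of $S$ lie in $V_t\cup A_t$.

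For $t\in\Theta$, let $t_1,\dots,t_n$ be its children in $\Theta$. When the sets $C_{t_i}$ are contracted in $F$, each becomes a vertex that separates $u$ from $v$. Number them in the order in which a $u$--$v$ path meets them. If a connected subset of $C_t$ avoids all the sets $C_{t_i}$, then it is adjacent to at most two of them, and these are consecutive. Otherwise one of them could be bypassed.

Create a path of bags $A_t\cup A_{t_i}\cup A_{t_{i+1}}$ for $0\le i\le n$, where $A_{t_0}=A_{t_{n+1}}=\emptyset$. For $i\geq1$, attach the path of $t_i$ to the $i$-th bag. A vertex of $X\cap V_t$ belongs to one set $A_{t_i}$ or to two consecutive ones, so the bags that contain any given vertex form a subtree. A component $S$ as above, together with its neighbors in $V_t$, is a connected subset of $C_t$ that avoids all the sets $C_{t_i}$. So all neighbors of $S$ lie in one bag. The same argument applies to an edge of $P[X]$ with one end in $V_t$ and the other in $V_t\cup A_t$. This proves (ii).
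\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:minorfree}]
Root the tree decomposition of Theorem~\ref{thm:structure}, and assume $a\ge1$. We derive a connected decomposition $T$ with $V_o=\emptyset$ from it. Once $V_t$ is defined, create a child for each component $U$ of $G[C_t\setminus V_t]$. Its margin is the intersection of $U$ with the highest bag that meets $U$. By induction, $V_t\cup A_t$ lies in the bag used for $t$, and the adhesion of each child of $t$ lies in the intersection of this bag with one of its child bags. So the adhesions have size at most $a$, and every $s$-piece of $T$ belongs to $\mathcal N(a,s)^{+a}$.

Merge the clusters of Lemma~\ref{lem:coarsen}. Every adhesion is a clique in the union of the torsos. This union has bounded chromatic number, because the torsos do and they are glued along cliques. Hence the merged decomposition is $c$-guided for a bounded $c$. Its $s$-pieces belong to the class $\mathcal P_s$ of graphs $P$ that have a set $X$ satisfying (ii) with $k=a$, such that every component of $P-X$ is in $\mathcal N(a,s)^{+a}$. By Lemma~\ref{lem:glue}, it remains to show that each $\mathcal P_s$ is tame.

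Decompose $P\in\mathcal P_s$ as a star, with root margin $X$ and one leaf for each component of $P-X$. By (ii), the adhesions are cliques in a graph of treewidth less than $3a$. So they have size at most $3a$, and $3a$ names suffice. Host each vertex of $X$ on itself and the components adjacent to it. This shows that the decomposition is $(3a+1)$-guided. An $s'$-piece at the root has treewidth less than $3a+s'$, and a piece at a leaf belongs to $\mathcal N(a,s)^{+4a}$. These two classes are tame by Lemmas~\ref{lem:mso} and~\ref{lem:surface}. A second application of Lemma~\ref{lem:glue} shows that $\mathcal P_s$ is tame.
\end{proof}

\end{document}
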